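\documentclass{elsarticle}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\e}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\begin{frontmatter}
\title{Partial regularity for minimizing $p$-biharmonic and polyharmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study maps from an open set of $\R^n$ into an arbitrary closed manifold which locally minimize $\int|\Delta u|^p$, or its analogue of any order $k\geq 2$. For all $1<p<\infty$, we show that they are regular outside a closed set of zero $\mathcal H^{n-kp}$ measure, and that bounded sequences of minimizers are strongly compact. The main tool is a Luckhaus lemma in $W^{k,p}$.
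\end{abstract}
\end{frontmatter}

\section{Introduction}

Consider the extrinsic energy of order $k$,
\begin{align}\label{E}
\int|\D u|^p\,dx,\qquad
\D u=\begin{cases}\Delta^{k/2}u&\mbox{if $k$ is even},\\ \nabla\Delta^{(k-1)/2}u&\mbox{if $k$ is odd},\end{cases}
\qquad 1<p<\infty,
\end{align}
for maps $u$ from an open set $\Omega\subset\R^n$, $n\geq2$, into a smooth compact submanifold $N\subset\R^L$ without boundary. We call $u\in W^{k,p}_{loc}(\Omega;N)$ a {\sl local minimizer} if
$$\int_K|\D u|^p\,dx\leq\int_K|\D w|^p\,dx$$
for every compact set $K\subset\Omega$ and every $w\in W^{k,p}_{loc}(\Omega;N)$ equal to $u$ outside $K$. For $k=2$, these are the minimizing $p$-biharmonic maps. For $p=2$, they are the minimizing polyharmonic maps, and an integration by parts shows that $\int|\nabla^ku|^2$ has the same local minimizers.

\medskip
Minimizers can be discontinuous when $n>kp$, and the basic problem of the theory is the following: {\sl Is every local minimizer regular outside a closed set of zero $(n-kp)$-dimensional Hausdorff measure?}

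\medskip
For $k=1$, this is the theorem of Schoen-Uhlenbeck \cite{SU} when $p=2$, and of Hardt-Lin \cite{HL} and Luckhaus \cite{Lu} for general $p$. For $k\geq2$, the answer is known to be positive in the following situations.
\begin{itemize}
\item If $k=p=2$, see Chang-Wang-Yang \cite{CWY} for spheres, Wang \cite{Wa} and Struwe \cite{St} for general targets. These works cover all stationary maps.
\item If $p=2$ and $n=2k$, see Gastel-Scheven \cite{GS}, and Goldstein, Strzelecki and Zatorska-Goldstein \cite{GSZ} for spheres.
\item If $k=2$, $n=2p\geq4$ and $N$ is a sphere, Strzelecki \cite{Sz} proved the continuity of critical points.
\item If $p=2$ and $\pi_1(N)=\dots=\pi_{2k-1}(N)=0$, see Gastel \cite{Ga}.
\end{itemize}
We mention also the regularity criterion of Angelsberg-Pumberger \cite{AP}, which requires smallness in a Morrey norm, and the monotonicity formula of Blatt \cite{Bl} for $k=3$, $p=2$, valid in a bounded range of dimensions. As far as we know, the problem has remained open for general targets and dimensions, both for $k=2$, $p\neq2$ and for $k\geq3$.

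\medskip
Two tools of the first order theory are missing. The first one is the monotonicity formula, on which all the results for $k=p=2$ in high dimensions rely. The second one is the lemma of Luckhaus \cite{Lu}, which joins two nearby $N$-valued maps across a thin layer. Its proof uses piecewise homogeneous extensions, and these do not belong to $W^{2,p}$. For this reason, Hong-Wang \cite{HW} and Gastel \cite{Ga} built their comparison maps under topological assumptions on $N$, while Scheven \cite{Sc} proved the compactness of minimizing biharmonic maps by an analysis of defect measures, based on monotonicity.

\medskip
Our aim is to solve the above problem for every order, exponent, dimension and target.

\begin{thm}\label{main1}
Let $k\geq2$, $1<p<\infty$ and let $u$ be a local minimizer of \eqref{E}. There is a relatively closed set $\Sigma\subset\Omega$ such that $u\in C^{k-1,\gamma}_{loc}(\Omega\setminus\Sigma)$ for all $\gamma\in(0,1)$, and
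$$\mathcal H^{n-kp}(\Sigma)=0\;\mbox{ if } n>kp,\qquad \Sigma=\emptyset\;\mbox{ if } n\leq kp.$$
If $p=2$, then $u\in C^\infty(\Omega\setminus\Sigma)$.
\end{thm}

We obtain also the compactness of minimizers in the same generality.

\begin{thm}\label{main2}
Let $k\geq2$, $1<p<\infty$ and let $(u_i)$ be local minimizers of \eqref{E} in $\Omega$, whose energies are bounded on each compact subset. Then a subsequence converges strongly in $W^{k,p}_{loc}(\Omega)$ to a local minimizer. The same is true for the energy $\int|\nabla^ku|^p$.
\end{thm}

No monotonicity formula is used. Both theorems rest on an extension of the Luckhaus lemma to $W^{k,p}$. To state it, denote
$$e(u)=\sum_{j=1}^k|\nabla^ju|^{kp/j}.$$
All the terms of $e(u)$ scale in the same way. By the Gagliardo-Nirenberg inequality \cite{Ni}, for any ball $B$ and $1\leq j\leq k$,
\begin{align}\label{GN}
\int_B|\nabla^jf|^{kp/j}dx\leq C_B\|f\|_{L^\infty(B)}^{(k-j)p/j}\|f\|^p_{W^{k,p}(B)},
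\end{align}
so $e(u)$ is locally integrable for $u\in W^{k,p}_{loc}(\Omega;N)$.

\begin{prop}\label{luck}
Let $k\geq2$ and $1<p<\infty$. There exist $C_0=C_0(n,k,p,N)$ and, for each $\Lambda>0$, a number $\eta=\eta(n,k,p,N,\Lambda)>0$ with the following property. Let $t:\R^n\to\R$ be $1$-Lipschitz, $\delta>0$, and assume that $A=\{|t|<\delta\}$ is bounded. If $u,v\in W^{k,p}(A;N)$ satisfy
\begin{align}\label{hyp}
\int_A\big[e(u)+e(v)\big]dx\leq\Lambda\delta^{n-kp},\qquad\int_A|u-v|^pdx\leq\eta\delta^n,
\end{align}
then there is $w\in W^{k,p}(A;N)$ such that $w=u$ in $A\cap\{t>\delta/2\}$, $w=v$ in $A\cap\{t<-\delta/2\}$ and
\begin{align}\label{concl}
\int_Ae(w)\,dx\leq C_0\int_A\Big[e(u)+e(v)+\delta^{-kp}|u-v|^p\Big]dx.
\end{align}
\end{prop}

As in \cite{Lu}, we interpolate between $u$ and $v$ only on a low dimensional skeleton of a grid, where they are uniformly close. We reach this skeleton by composing with a smooth map $X$ which has singularities of codimension larger than $kp$, and we average over the translations of the grid. The averaging goes back to Federer-Fleming \cite{FF}. The map $X$ is close in spirit to the opening of Brezis-Li \cite{BL} and to the thickening of Bousquet-Ponce-Van Schaftingen \cite{BPV}.

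\medskip
The composition alone is not enough. Indeed, $\nabla^k(u\circ X)$ contains a term of size $\delta^{1-k}|\nabla u|$, whose energy blows up as $\delta\to0$ even for a smooth map $u$. The key point is to add to $u\circ X$ the correction $\bar u-\bar u\circ X$, where $\bar u$ is a mollification of $u$, after truncating it so as to stay near $N$. The correction cancels the bad terms, and the truncation acts only on a set where the energy of $u$ pays for them.

\medskip
Theorem \ref{main1} then follows from a blow-up argument of the type used in \cite{HL,Lu}. Let us point out what we do not prove. We treat minimizers and not stationary maps, and we do not know if the dimension of $\Sigma$ is always at most $n-\lfloor kp\rfloor-1$, as it is for $k=1$ and for $k=p=2$ \cite{HL,Sc}.

\medskip
Section 2 contains the proof of Proposition \ref{luck}. We prove Theorem \ref{main1} in section 3 and Theorem \ref{main2} in section 4, and an estimate for the blow-up limit is left to the appendix. Unless otherwise indicated, the constants $C$ depend only on $n$, $k$, $p$ and $N$.

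\section{Interpolation in a thin layer}

Fix $\rho>0$ and $\Pi\in C_c^\infty(\R^L;\R^L)$ such that $\Pi$ is the nearest point projection onto $N$ in the $3\rho$-neighborhood of $N$. By the chain rule and Young's inequality, for bounded maps $f,g\in W^{k,p}_{loc}$,
\begin{align}\label{chain}
e(f+g)\leq Ce(f)+Ce(g),\qquad e(\Pi\circ f)\leq Ce(f).
\end{align}
Throughout this section, we denote
$$a=\sqrt n,\qquad \Q=(0,1)^n,\qquad \ell=\min\big(\lfloor kp\rfloor,n\big)\geq 2.$$

\subsection{A singular projection onto a skeleton.}

\begin{lem}\label{grid}
There exist a $\Z^n$-periodic set $T$, which is a locally finite union of affine subspaces of codimension at least two, and a periodic function $r:\R^n\setminus T\to(0,1]$ with $\int_\Q r^{-kp}dx<\infty$, such that the following holds. There are smooth maps $\Phi:\R^n\setminus T\to\R^n$ and $\sigma_S:\R^n\setminus T\to[0,1]$, for each $S\subset\Z^n$, satisfying
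\begin{enumerate}
\item[(i)] $\Psi(x):=\Phi(x)-x$ is periodic, $|\Psi|\leq a$, and $|\nabla^j\Psi|+|\nabla^j\sigma_S|\leq Cr^{-j}$ for $1\leq j\leq k$;
\item[(ii)] $\sigma_S(x)=1$ if all the points of $\Z^n\cap\overline B_a(x)$ belong to $S$, and $\sigma_S(x)=0$ if none of them does;
\item[(iii)] if $0<\sigma_S(x)<1$, then at most $\ell-1$ coordinates of $\Phi(x)$ are not integers.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.} Let $d_i(x)={\rm dist}(x_i,\Z+\frac12)$. If $\ell=n$, we take $T=\emptyset$ and $r\equiv\frac18$. If $\ell<n$, let $T$ be the set where at least $\ell+1$ of the $d_i$ vanish, and
$$r(x)=\frac1{4\pi a}\left[\sum_{|I|=\ell+1}\Big(\sum_{i\in I}\cos^2\pi x_i\Big)^{-1}\right]^{-1/2},$$
where $I$ runs over subsets of $\{1,\dots,n\}$. Then $r$ is comparable to ${\rm dist}(\cdot,T)$, and $T$ has codimension $\ell+1>kp$. Hence $r^{-kp}\in L^1(\Q)$. Moreover,
$$|\nabla^j(1/r)|\leq Cr^{-1-j},\qquad r\leq\frac14\max_{i\in I}d_i\leq\frac18\quad\mbox{whenever }|I|=\ell+1.$$
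In both cases, at each point of $\R^n\setminus T$,
\begin{align}\label{active}
\mbox{at most $\ell$ indices $i$ satisfy } d_i<3r.
\end{align}

Choose a smooth function $H:\R\to[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Set
$$\xi_i=\frac{x_i-\lfloor x_i\rfloor-\frac12}{r(x)},\qquad \Phi_i(x)=\lfloor x_i\rfloor+H(\xi_i),\qquad\lambda_i=H(\xi_i-2),$$
and, with $\lfloor x\rfloor$ taken coordinatewise,
$$\sigma_S(x)=\sum_{m\in\{0,1\}^n}{\bf 1}_S\big(\lfloor x\rfloor+m\big)\prod_{i:\,m_i=1}\lambda_i\prod_{i:\,m_i=0}(1-\lambda_i).$$
Notice that $|\xi_i|=d_i/r$. When $x_i$ is close to an integer, $|\xi_i|>3$. Then $\Phi_i$ equals this integer, and only the lattice points having it as $i$-th coordinate contribute to $\sigma_S$. So $\Phi$ and $\sigma_S$ are smooth outside $T$. As $|\nabla^j\xi_i|\leq Cr^{-j}$ on $\{|\xi_i|\leq3\}$, we get (i). Since $\sigma_S(x)$ is a convex combination of the values of ${\bf 1}_S$ at the vertices of a unit cube containing $x$, we get (ii).

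Finally, $\Phi_i$ is an integer as soon as $|\xi_i|\geq1$. If $0<\sigma_S(x)<1$, some $\lambda_i$ lies in $(0,1)$, so that $1<\xi_i<3$. This index is one of those counted in \eqref{active}, and $\Phi_i$ is an integer. At most $\ell-1$ indices are left with $|\xi_j|<1$, which gives (iii). \qed

\medskip
We shall use the fact that $T$ is removable: a function which is smooth outside $T$, and whose derivatives up to order $k$ are in $L^p$, belongs to $W^{k,p}$. This holds because almost every line parallel to a coordinate axis misses $T$.

\subsection{Proof of Proposition \ref{luck}.}

After a dilation, we can assume that $\delta=40a$. Write $A_j=\{|t|<ja\}$, so that $A=A_{40}$, and
$$I=\int_A\big[e(u)+e(v)+|u-v|^p\big]dx.$$
Mollifying a Lipschitz function of $t$, we find $\chi\in C^\infty(\R^n;[0,1])$ such that
$$\chi=1\mbox{ in }A_2,\qquad\chi=0\mbox{ outside }A_{10},\qquad|\nabla\chi|\leq\frac1{2a},\qquad|\nabla^j\chi|\leq C\;\;(j\leq k).$$
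For $h\in\Q$, define
$$X_h(x)=x+\chi(x)\Psi(x-h),\qquad s_h(x)=\sigma_{S_h}(x-h),$$
where $S_h=\{m\in\Z^n:t(m+h)<0\}$. By Lemma \ref{grid}, $s_h=1$ on $\{t<-a\}$ and $s_h=0$ on $\{t>a\}$. Furthermore,
\begin{align}\label{der}
|X_h(x)-x|\leq a,\qquad|\nabla^jX_h(x)|+|\nabla^js_h(x)|\leq Cr(x-h)^{-j}\quad(1\leq j\leq k).
\end{align}
The compositions with $X_h$ are controlled by the next lemma, which is proved at the end of this section.

\begin{lem}\label{comp}
Let $f\in W^{k,p}(A_{30})$ be bounded, with $e(f)\in L^1(A_{30})$, and let $\omega_h$ be $s_h$ or $1-s_h$.
\begin{enumerate}
\item[(i)] If $Z\subset A_{30}$ is a null set, then $A_{20}\cap X_h^{-1}(Z)$ is a null set for a.e.~$h$.
\item[(ii)] For a.e.~$h$, we have $\omega_h\,f\circ X_h\in W^{k,p}(A_{20})$. With $C$ depending also on an upper bound for $\|f\|_\infty$,
$$\int_\Q\int_{A_{20}}e(\omega_h\,f\circ X_h)\,dx\,dh\leq C\int_{A_{30}}\Big[e(f)+\sum_{i=0}^k|\nabla^if|^p\Big]dx.$$
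\item[(iii)] Let $Y_f(h)$ be the essential supremum of $|f\circ X_h|$ on $\{0<s_h<1\}$. For any $\tau>0$,
$$\int_\Q Y_f(h)^{kp}\,dh\leq\tau\int_{A_{30}}|\nabla f|^{kp}dx+C_\tau\int_{A_{30}}|f|^{kp}dx.$$
\end{enumerate}
\end{lem}

Let $\kappa\in C_c^\infty(B_1)$ have integral $1$ and vanishing moments of orders $1,\dots,k-1$. Set
$$\bar u=\kappa*u,\qquad F=u-\bar u,\qquad G=v-\bar u\quad\mbox{in }A_{30}.$$
As $u$ is bounded, $|\nabla^j\bar u|\leq C$ for $0\leq j\leq k$. Jensen's inequality and Taylor's formula give respectively
\begin{align}\label{moll}
\int_{A_{30}}e(\bar u)\,dx\leq CI,\qquad\sum_{i=0}^k\int_{A_{30}}|\nabla^iF|^pdx\leq C\int_A|\nabla^ku|^pdx\leq CI.
\end{align}
Interpolating between the orders $0$ and $k$ on each unit cube of the grid which meets $A_{30}$, we have also $\sum_{i\leq k}\int_{A_{30}}|\nabla^i(v-u)|^pdx\leq CI$. Since $G=F+(v-u)$, it follows that
\begin{align}\label{FG}
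\int_{A_{30}}\Big[e(F)+e(G)+\sum_{i=0}^k\big(|\nabla^iF|^p+|\nabla^iG|^p\big)\Big]dx\leq CI.
\end{align}

Choose now $\Theta\in C_c^\infty(\R^L;\R^L)$ with $|\Theta|\leq\rho$ and $\Theta(y)=y$ for $|y|\leq\rho/2$. In $A_{20}$, we define
\begin{align}\label{z1}
z_h=(1-s_h)\,u\circ X_h+s_h\,v\circ X_h+\Theta(b_h),\qquad\mbox{where }\;b_h=\bar u-\bar u\circ X_h.
\end{align}
Equivalently,
\begin{align}\label{z2}
z_h=\bar u+(1-s_h)\,F\circ X_h+s_h\,G\circ X_h+\big[\Theta(b_h)-b_h\big].
\end{align}
The first formula will show that $z_h$ is close to $N$, and the second one will bound its energy.

\medskip
Consider the last term of \eqref{z2}. It is smooth outside $T+h$ and vanishes in $\{|b_h|<\rho/2\}$. By \eqref{der}, its derivatives of order $j$ are bounded by $Cr(x-h)^{-j}$. On the other hand,
$$|b_h(x)|\leq a\sup_{B_a(x)}|\nabla\bar u|\leq CM(x),\qquad M(x):=\int_{B_{2a}(x)}|\nabla u|\,dy.$$
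Therefore
$$e\big(\Theta(b_h)-b_h\big)\leq Cr(x-h)^{-kp}\,{\bf 1}_{\{|b_h|\geq\rho/2\}}\leq Cr(x-h)^{-kp}M(x)^{kp}.$$
We integrate first in $h$, then in $x$, and use $\int_{A_{20}}M^{kp}dx\leq C\int_A|\nabla u|^{kp}dx\leq CI$. The other terms of \eqref{z2} are estimated by \eqref{moll}, \eqref{FG} and Lemma \ref{comp} (ii). We conclude that $z_h\in W^{k,p}(A_{20})$ for a.e.~$h$, and
\begin{align}\label{avz}
\int_\Q\int_{A_{20}}e(z_h)\,dx\,dh\leq CI.
\end{align}

Next, apply Lemma \ref{comp} (iii) to $u-v$. As $|u-v|^{kp}\leq C|u-v|^p$, the assumption \eqref{hyp} yields
$$\int_\Q Y_{u-v}(h)^{kp}\,dh\leq C\tau\Lambda+C_\tau\eta.$$
We fix $\tau$ and then $\eta$, depending on $\Lambda$, so that the right hand side is at most $\rho^{kp}/4$. By Chebyshev's inequality, \eqref{avz} and Lemma \ref{comp} (i), there is $h\in\Q$ such that $u\circ X_h$ and $v\circ X_h$ take their values in $N$ almost everywhere, and
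$$Y_{u-v}(h)\leq\rho,\qquad z_h\in W^{k,p}(A_{20}),\qquad\int_{A_{20}}e(z_h)\,dx\leq4CI.$$
The last constant does not depend on $\Lambda$.

For this $h$, \eqref{z1} shows that ${\rm dist}(z_h,N)\leq2\rho$ almost everywhere. Outside $A_{10}$, we have $X_h(x)=x$ and $b_h=0$, so $z_h=u$ where $t>0$ and $z_h=v$ where $t<0$. We take $w=\Pi\circ z_h$ in $A_{20}$, and extend it to $A$ by $u$ and $v$. The estimate \eqref{concl} follows from \eqref{chain}. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{comp}.} For fixed $y$, the map $x\mapsto x+\chi(x)\Psi(y)$ is a diffeomorphism of $\R^n$ with Jacobian at least $\frac12$, because $|\nabla\chi||\Psi|\leq\frac12$. Using the periodicity of $r$ and $\Psi$, we get for any Borel function $g\geq0$,
\begin{align}\label{av}
\begin{split}
\int_\Q\int_{A_{20}}\frac{g(X_h(x))}{r(x-h)^{kp}}\,dx\,dh&=\int_\Q\frac1{r(y)^{kp}}\int_{A_{20}}g\big(x+\chi(x)\Psi(y)\big)\,dx\,dy\\
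&\leq C\int_{A_{21}}g\,dx.
\end{split}
\end{align}
This gives (i). If $f$ is smooth, \eqref{der} and the chain rule imply
$$|\nabla^j(\omega_h\,f\circ X_h)|\leq Cr(x-h)^{-j}\sum_{i=0}^j|\nabla^if|\circ X_h.$$
We raise this to the power $kp/j$ and apply \eqref{av}. As $T$ is removable, $\omega_h\,f\circ X_h\in W^{k,p}(A_{20})$ for a.e.~$h$, and
\begin{align}\label{av2}
\int_\Q\int_{A_{20}}e(\omega_h\,f\circ X_h)\,dx\,dh\leq C\sum_{j=1}^k\sum_{i=0}^j\int_{A_{21}}|\nabla^if|^{kp/j}dx.
\end{align}
For a general $f$, take mollifications $f_\nu$. They converge to $f$ in $W^{j,kp/j}(A_{21})$ for every $1\leq j\leq k$. We apply \eqref{av} and \eqref{av2} to the differences $f_{\nu+1}-f_\nu$, along a rapidly converging subsequence. For a.e.~$h$, we find that $f_\nu\circ X_h\to f\circ X_h$ almost everywhere, and that $\omega_h\,f_\nu\circ X_h$ converges in $W^{k,p}(A_{20})$. By Fatou's lemma, \eqref{av2} remains true for $f$. Now (ii) follows, since $p\leq kp/j\leq kp/i$ for $1\leq i\leq j$, and $|f|^{kp/j}\leq C|f|^p$.

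\medskip
It suffices to prove (iii) for smooth $f$, because $Y_f\leq\liminf Y_{f_\nu}$ almost everywhere. If $0<s_h(x)<1$, then $|t(x)|\leq a$, so $\chi(x)=1$ and $X_h(x)=h+\Phi(x-h)$. By Lemma \ref{grid} (iii), this point lies in a closed $(\ell-1)$-dimensional face $\Gamma$ of the grid $h+\Z^n$, and $\Gamma\subset A_4$. As $\ell-1<kp$, the embedding of $W^{1,kp}(\Gamma)$ into $C(\Gamma)$ is compact. Hence for any $\tau>0$,
$$\sup_\Gamma|f|^{kp}\leq\tau\int_\Gamma|\nabla f|^{kp}d\mathcal H^{\ell-1}+C_\tau\int_\Gamma|f|^{kp}d\mathcal H^{\ell-1}.$$
We sum over all the faces contained in $A_4$ and integrate in $h$. By Fubini's theorem, $\int_\Q\sum_\Gamma\int_\Gamma g\,d\mathcal H^{\ell-1}dh\leq\binom n{\ell-1}\int_{A_4}g\,dx$ for $g\geq0$. Renaming $\tau$, we obtain (iii). \qed

\section{Proof of Theorem \ref{main1}}

We recall the interior Calder\'on-Zygmund estimate: for concentric balls $B'\Subset B$ and $1<q<\infty$,
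\begin{align}\label{CZ}
\|f\|_{W^{k,q}(B')}\leq C_{q,B',B}\big(\|\D f\|_{L^q(B)}+\|f\|_{L^1(B)}\big).
\end{align}
We need also an estimate for the problem which appears after blow-up. Its proof is in the appendix.

\begin{lem}\label{limit}
Let $Z$ be a linear subspace of $\R^L$ and $v\in W^{k,p}(B_1;Z)$. Let $b$ be a constant, in $\R^L$ if $k$ is even and in $\R^{L\times n}$ if $k$ is odd, and assume that $\|v\|_{W^{k,p}(B_1)}+|b|\leq C_1$. If $v$ minimizes $\int_{B_1}|\D v+b|^pdx$ with respect to compactly supported $Z$-valued perturbations, then for any $q<\infty$,
$$\|\nabla^kv\|_{L^q(B_{1/4})}\leq C(n,k,p,L,q,C_1).$$
\end{lem}

The main step is the following decay property.

\begin{lem}\label{decay}
For any $\beta\in(0,1)$, there exist $\e_\beta>0$ and $\theta\in(0,\frac14)$ such that every local minimizer in $B_1$ with $\int_{B_1}e(u)\,dx\leq\e_\beta$ satisfies
\begin{align}\label{dec}
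\int_{B_\theta}e(u)\,dx\leq\theta^{n-\beta}\int_{B_1}e(u)\,dx.
\end{align}
\end{lem}

\noindent{\bf Proof.} Let $\theta\in(0,\frac14)$, to be chosen at the end. Suppose that there are local minimizers $u_i$ for which \eqref{dec} fails, while
$$\e_i^p:=\int_{B_1}e(u_i)\,dx\to0.$$
Then $\e_i>0$. We pass to subsequences without further mention. No constant below depends on $\theta$.

\medskip
{\sl Step 1. Normalization.} Let $P_i$ be the polynomial of degree at most $k-1$ such that $\nabla^j(u_i-P_i)$ has zero mean in $B_1$ for $0\leq j\leq k-1$. By Poincar\'e's inequality, $\|u_i-P_i\|_{W^{k,p}(B_1)}\leq C\e_i$. For $j\geq1$, the mean of $\nabla^ju_i$ is $O(\e_i^{j/k})$. A descending induction on $j$ then gives $|\nabla^jP_i|\leq C\e_i^{j/k}$ in $B_1$ for all $j\geq1$. In particular, $P_i$ converges uniformly to a point $y\in N$.

For large $i$, the map $Q_i=\Pi\circ P_i$ is $N$-valued, and the chain rule yields
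\begin{align}\label{Qi}
|\nabla^jQ_i|\leq C\e_i^{j/k}\quad\mbox{in }B_1,\qquad1\leq j\leq k+1.
\end{align}
Thus $e(Q_i)\leq C\e_i^p$, and $\e_i^{-1}\D Q_i$ converges uniformly to a constant $b$ with $|b|\leq C$. Set
$$v_i=\frac{u_i-Q_i}{\e_i}.$$
As $Q_i(x)$ is the point of $N$ nearest to $P_i(x)$, we have $|u_i-Q_i|\leq2|u_i-P_i|$. Together with \eqref{Qi}, this shows that $\|v_i\|_{W^{k,p}(B_1)}\leq C$. So $v_i$ converges to some $v$, weakly in $W^{k,p}(B_1)$, strongly in $W^{k-1,p}(B_1)$ and almost everywhere. Moreover,
$$\big|u_i-Q_i-D\Pi(Q_i)(u_i-Q_i)\big|\leq C|u_i-Q_i|^2.$$
Dividing by $\e_i$, we see that $v$ takes its values in $Z:=T_yN$. We may also assume that $\e_i^{-p}e(u_i)\,dx$ converges weakly to a finite measure $\mu$ on $B_1$.

\medskip
{\sl Step 2. The limit is a minimizer, and the convergence is strong.} Let $\psi\in W^{k,p}(B_1;Z)$ be equal to $v$ outside $B_{R_0}$, where $R_0<1$. Take $R\in(R_0,1)$ with $\mu(\partial B_R)=0$, and $\delta>0$ so small that $R_0<R-\delta$ and $R+\delta<1$. Denote $A=\{R-\delta<|x|<R+\delta\}$.

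For $\varphi\in C^\infty(\overline B_1;Z)$ and large $i$, the map $\widetilde u_i=\Pi(Q_i+\e_i\varphi)$ is $N$-valued. Since $Q_i\to y$ in $C^k(\overline B_1)$,
$$\frac{\widetilde u_i-Q_i}{\e_i}=\int_0^1D\Pi(Q_i+s\e_i\varphi)\varphi\,ds\longrightarrow D\Pi(y)\varphi=\varphi\quad\mbox{in }C^k(\overline B_1).$$
Consequently, $\e_i^{-1}(u_i-\widetilde u_i)\to v-\varphi$ in $L^p(B_1)$, and uniformly in $B_1$,
$$\e_i^{-1}\D\widetilde u_i\to\D\varphi+b,\qquad\e_i^{-p}e(\widetilde u_i)\leq C\big(1+|\nabla^k\varphi|^p\big)+o(1).$$
For large $i$, the pair $(u_i,\widetilde u_i)$ satisfies \eqref{hyp} with $\Lambda=1$ and $t(x)=|x|-R$. Proposition \ref{luck} provides an $N$-valued competitor, equal to $\widetilde u_i$ in $B_{R-\delta}$ and to $u_i$ outside $B_{R+\delta}$. By the minimality of $u_i$ and \eqref{concl},
\begin{align*}
\limsup_{i\to\infty}\int_{B_R}|\e_i^{-1}\D u_i|^pdx\leq&\int_{B_R}|\D\varphi+b|^pdx+C\mu(\overline A)\\
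&+C\int_A\Big[1+|\nabla^k\varphi|^p+\delta^{-kp}|v-\varphi|^p\Big]dx.
\end{align*}
Let $\varphi\to\psi$ in $W^{k,p}(B_1)$. The term with $\delta^{-kp}$ disappears, because $\psi=v$ in $A$. Letting then $\delta\to0$, we arrive at
\begin{align}\label{limsup}
\limsup_{i\to\infty}\int_{B_R}|\e_i^{-1}\D u_i|^pdx\leq\int_{B_R}|\D\psi+b|^pdx.
\end{align}
As $\e_i^{-1}\D u_i\rightharpoonup\D v+b$, lower semicontinuity shows that $v$ satisfies the assumptions of Lemma \ref{limit}. Taking $\psi=v$ in \eqref{limsup} and using the uniform convexity of $L^p$, we get $\D v_i\to\D v$ in $L^p_{loc}(B_1)$. By \eqref{CZ},
\begin{align}\label{strong}
v_i\to v\quad\mbox{in }W^{k,p}(B_{1/2}).
\end{align}

{\sl Step 3. Conclusion.} We claim that
\begin{align}\label{lower}
\e_i^{-p}\int_{B_{1/2}}|\nabla^j(\e_iv_i)|^{kp/j}dx\to0\quad\mbox{for }1\leq j<k.
\end{align}
Indeed, fix $\varphi\in C^\infty(\overline B_1)$. We have $\e_i^{-p}|\e_i\nabla^j\varphi|^{kp/j}\to0$ uniformly, and $|\e_i(v_i-\varphi)|\leq{\rm diam}(N)+1$ for large $i$. Applying \eqref{GN} to $\e_i(v_i-\varphi)$ and using \eqref{strong}, we bound the upper limit in \eqref{lower} by $C\|v-\varphi\|^p_{W^{k,p}(B_{1/2})}$. This quantity can be made arbitrarily small, so the claim holds.

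Since $u_i=Q_i+\e_iv_i$, it follows from \eqref{chain}, \eqref{strong} and \eqref{lower} that
$$\limsup_{i\to\infty}\e_i^{-p}\int_{B_\theta}e(u_i)\,dx\leq C\theta^n+C\int_{B_\theta}|\nabla^kv|^pdx\leq C_\beta\theta^{n-\beta/2}.$$
For the last inequality, we used H\"older's inequality and Lemma \ref{limit} with $q=2np/\beta$. If $\theta$ is chosen so that $C_\beta\theta^{\beta/2}<1$, then \eqref{dec} holds for large $i$, a contradiction. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main1} completed.} Define
$$\mathcal E(x,s)=s^{kp-n}\int_{B_s(x)}e(u)\,dy,\qquad\Sigma=\Big\{x\in\Omega:\liminf_{s\to0}\mathcal E(x,s)>0\Big\}.$$
Recall that $e(u)\in L^1_{loc}(\Omega)$. Hence $\Sigma$ is empty if $n\leq kp$, and $\mathcal H^{n-kp}(\Sigma)=0$ if $n>kp$, by the standard density theorem \cite[Section 2.4.3]{EG}.

After scaling, Lemma \ref{decay} says that $\mathcal E(x,s)\leq\e_\beta$ implies $\mathcal E(x,\theta s)\leq\theta^{kp-\beta}\mathcal E(x,s)$, whenever $B_s(x)\Subset\Omega$. By iteration,
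\begin{align}\label{iter}
\mathcal E(x,s_0)\leq\e_\beta\quad\Longrightarrow\quad\mathcal E(x,s)\leq C_\beta(s/s_0)^{kp-\beta}\quad\mbox{for }0<s\leq s_0.
\end{align}
Let $x_0\in\Omega\setminus\Sigma$. There is $s_0>0$ such that $B_{2s_0}(x_0)\Subset\Omega$ and $\mathcal E(x,s_0)\leq\e_{1/2}$ for all $x\in B:=B_{s_0}(x_0)$. By \eqref{iter} with $\beta=\frac12$, $\mathcal E(x,s)\to0$ as $s\to0$, uniformly for $x\in B$. So $B\cap\Sigma=\emptyset$, and $\Sigma$ is relatively closed. Starting from a smaller radius, we can now use \eqref{iter} with any $\beta\in(0,1)$. Thus
\begin{align}\label{morrey}
\int_{B_s(x)}|\nabla^ku|^pdy\leq C(u,B,\beta)\,s^{n-\beta}\quad\mbox{for }x\in B,\;0<s\leq s_0.
\end{align}
By Morrey's Dirichlet growth theorem, $\nabla^{k-1}u\in C^{0,1-\beta/p}_{loc}(B)$ for all $\beta\in(0,1)$.

\medskip
It remains to prove the smoothness in $B$ when $p=2$. Let $P=D\Pi(u)$, the orthogonal projection onto $T_uN$. The variations $\Pi(u+s\varphi)$ with $\varphi\in C_c^\infty(B;\R^L)$ give $\int\D u\cdot\D(P\varphi)\,dx=0$. Differentiating $u=\Pi(u)$, we have also $\D u=P\D u+W$, where $W$ is a smooth function of $(u,\dots,\nabla^{k-1}u)$. Therefore
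$$\int\D u\cdot\D\varphi\,dx=\int W\cdot\D\varphi\,dx-\int\D u\cdot\big[\D(P\varphi)-P\D\varphi\big]dx.$$
This is an equation of the form
$$(-\Delta)^ku=\sum_{j=0}^k{\rm div}^jF_j.$$
Here $F_k$ is a smooth function of $(u,\dots,\nabla^{k-1}u)$, and the other $F_j$ are polynomials of degree at most two in $\nabla^ku$, with coefficients of the same kind.

The term $F_k$ is H\"older continuous, so by Schauder's estimates its contribution to $\nabla^ku$ is also H\"older continuous. For $j<k$, \eqref{morrey} gives $\int_{B_s(x)}|F_j|\,dy\leq Cs^{n-1/2}$ locally. The contribution of $F_j$ to $\nabla^ku$ is, up to a smooth function, its convolution with a kernel which is $O(|x|^{1-n})$ near the origin, with gradient $O(|x|^{-n})$. It is then H\"older continuous as well. So $u\in C^{k,\gamma}_{loc}(B)$ for some $\gamma\in(0,1)$.

Finally, if $u\in C^{k+i,\gamma}_{loc}$, then $F_k\in C^{i+1,\gamma}_{loc}$ and $F_j\in C^{i,\gamma}_{loc}$ for $j<k$. Schauder's estimates give $u\in C^{k+i+1,\gamma}_{loc}$, and we conclude by induction. \qed

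\section{Proof of Theorem \ref{main2}}

The argument follows Step 2 above, but here the energy in the layer is not small and the limit map may be singular. Let $\mathcal A$ stand for $\D$ or $\nabla^k$. Since $N$ is bounded, \eqref{CZ} and \eqref{GN} show that $u_i$ is bounded in $W^{k,p}_{loc}(\Omega)$ and $e(u_i)$ is bounded in $L^1_{loc}(\Omega)$. Up to a subsequence, $u_i$ converges to some $u\in W^{k,p}_{loc}(\Omega;N)$, weakly in $W^{k,p}_{loc}$ and strongly in $W^{k-1,p}_{loc}$. We can also assume that $e(u_i)\,dx$ converges weakly to a Radon measure $\mu$.

\medskip
Let $K\subset\Omega$ be a nonempty compact set, and let $w\in W^{k,p}_{loc}(\Omega;N)$ be equal to $u$ outside $K$. Denote $U_R=\{{\rm dist}(\cdot,K)<R\}$. Choose $R>0$ such that $U_{2R}\Subset\Omega$, and such that $\{{\rm dist}(\cdot,K)=R\}$ is negligible for $\mu$ and for the Lebesgue measure. The last condition excludes only countably many values of $R$. For $0<\delta<R$, set
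$$t={\rm dist}(\cdot,K)-R,\qquad A=\{|t|<\delta\}.$$
Notice that $w=u$ in $A$.

For fixed $\delta$, the pairs $(u_i,u)$ satisfy the first condition in \eqref{hyp} with some $\Lambda$ independent of $i$. As $u_i\to u$ in $L^p(A)$, they satisfy the second one for large $i$. Proposition \ref{luck} gives a competitor equal to $w$ in $U_{R-\delta}$ and to $u_i$ outside $U_{R+\delta}$. By minimality,
$$\int_{U_R}|\mathcal Au_i|^pdx\leq\int_{U_R}|\mathcal Aw|^pdx+C\int_A\Big[e(u_i)+e(u)+\delta^{-kp}|u_i-u|^p\Big]dx.$$
Hence
$$\limsup_{i\to\infty}\int_{U_R}|\mathcal Au_i|^pdx\leq\int_{U_R}|\mathcal Aw|^pdx+C\mu(\overline A)+C\int_Ae(u)\,dx.$$
The constant $C_0$ in \eqref{concl} does not depend on $\Lambda$, so $C$ does not depend on $\delta$. Letting $\delta\to0$ and using lower semicontinuity, we obtain
$$\int_{U_R}|\mathcal Au|^pdx\leq\liminf_{i\to\infty}\int_{U_R}|\mathcal Au_i|^pdx\leq\limsup_{i\to\infty}\int_{U_R}|\mathcal Au_i|^pdx\leq\int_{U_R}|\mathcal Aw|^pdx.$$
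Thus $u$ is a local minimizer. The choice $w=u$ gives the convergence of the norms, so $\mathcal Au_i\to\mathcal Au$ in $L^p(U_R)$. Since $K$ is arbitrary, \eqref{CZ} yields $u_i\to u$ in $W^{k,p}_{loc}(\Omega)$. \qed

\section{Appendix}

This appendix is devoted to Lemma \ref{limit}, and the constants are now allowed to depend on $C_1$. Write $b=b'+b''$, where $b'$ has values in $Z$ and $b''$ has values in $Z^\perp$, and let $c=|b''|$. There is a $Z$-valued polynomial $P$ of degree at most $k$, with coefficients bounded by $C$, such that $\D P=b'$. One can take a multiple of $|x|^kb'$ if $k$ is even, and of $|x|^{k-1}b'x$ if $k$ is odd. Then $f=v+P$ minimizes $\int(|\D f|^2+c^2)^{p/2}dx$ among $Z$-valued maps. Set
$$V=\big(|\D f|^2+c^2\big)^{\frac{p-2}2}\D f,\qquad\mbox{so that }\;\|V\|_{L^1(B_1)}\leq C.$$
By \eqref{CZ}, it is enough to prove that $|\D f|\leq C$ in $B_{1/2}$.

\medskip
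If $k$ is even, the Euler-Lagrange equation is $\Delta^{k/2}V=0$. The interior estimates for polyharmonic functions give $|V|\leq C$ in $B_{1/2}$. As $|\D f|\leq c+C|V|^{1/(p-1)}$, the desired bound follows.

\medskip
If $k$ is odd, the equation is $\Delta^{(k-1)/2}{\rm div}\,V=0$. So $H={\rm div}\,V$ is polyharmonic, and $|H|\leq C\|V\|_{L^1(B_1)}\leq C$ in $B_{3/4}$. Let $g=\Delta^{(k-1)/2}f$ and
$$G(x,x_{n+1})=\big(g(x),\,c\,x_{n+1}\big).$$
Then $|\nabla G|^2=|\D f|^2+c^2$ does not depend on $x_{n+1}$, and therefore
$${\rm div}\big(|\nabla G|^{p-2}\nabla G\big)=(H,0)\quad\mbox{in }B_{3/4}\times\R\subset\R^{n+1}.$$
We use the following gradient estimate for the $p$-Laplace system, see \cite{DM,KM}. If $1<p<\infty$ and $G\in W^{1,p}(B_{2s})$ solves ${\rm div}(|\nabla G|^{p-2}\nabla G)=\widetilde H\in L^\infty$ in a ball of $\R^d$, $d\geq3$, then
$$\|\nabla G\|_{L^\infty(B_s)}\leq C\Big(s^{-d}\int_{B_{2s}}|\nabla G|^p\Big)^{1/p}+C\big(s\|\widetilde H\|_\infty\big)^{1/(p-1)}.$$
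Taking $d=n+1$, $s=\frac18$ and balls centered on $B_{1/2}\times\{0\}$, we get again $|\D f|\leq C$ in $B_{1/2}$. \qed

\begin{thebibliography}{99}

\bibitem{AP} G. Angelsberg, D. Pumberger, A regularity result for polyharmonic maps with higher integrability, Ann. Global Anal. Geom. 35 (2009), 63--81.

\bibitem{Bl} S. Blatt, Monotonicity formulas for extrinsic triharmonic maps and the triharmonic Lane-Emden equation, J. Differential Equations 262 (2017), 5691--5734.

\bibitem{BPV} P. Bousquet, A.C. Ponce, J. Van Schaftingen, Strong density for higher order Sobolev spaces into compact manifolds, J. Eur. Math. Soc. 17 (2015), 763--817.

\bibitem{BL} H. Brezis, Y.Y. Li, Topology and Sobolev spaces, J. Funct. Anal. 183 (2001), 321--369.

\bibitem{CWY} S.-Y.A. Chang, L. Wang, P.C. Yang, A regularity theory of biharmonic maps, Comm. Pure Appl. Math. 52 (1999), 1113--1137.

\bibitem{DM} F. Duzaar, G. Mingione, Local Lipschitz regularity for degenerate elliptic systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1361--1396.

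\bibitem{EG} L.C. Evans, R.F. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, 1992.

\bibitem{FF} H. Federer, W.H. Fleming, Normal and integral currents, Ann. of Math. 72 (1960), 458--520.

\bibitem{Ga} A. Gastel, Partial regularity of polyharmonic maps to targets of sufficiently simple topology, Z. Anal. Anwend. 35 (2016), 397--410.

\bibitem{GS} A. Gastel, C. Scheven, Regularity of polyharmonic maps in the critical dimension, Comm. Anal. Geom. 17 (2009), 185--226.

\bibitem{GSZ} P. Goldstein, P. Strzelecki, A. Zatorska-Goldstein, On polyharmonic maps into spheres in the critical dimension, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1387--1405.

\bibitem{HL} R. Hardt, F.-H. Lin, Mappings minimizing the $L^p$ norm of the gradient, Comm. Pure Appl. Math. 40 (1987), 555--588.

\bibitem{HW} M.-C. Hong, C. Wang, Regularity and relaxed problems of minimizing biharmonic maps into spheres, Calc. Var. Partial Differential Equations 23 (2005), 425--450.

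\bibitem{KM} T. Kuusi, G. Mingione, A nonlinear Stein theorem, Calc. Var. Partial Differential Equations 51 (2014), 45--86.

\bibitem{Lu} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, Indiana Univ. Math. J. 37 (1988), 349--367.

\bibitem{Ni} L. Nirenberg, On elliptic partial differential equations, Ann. Scuola Norm. Sup. Pisa 13 (1959), 115--162.

\bibitem{Sc} C. Scheven, Dimension reduction for the singular set of biharmonic maps, Adv. Calc. Var. 1 (2008), 53--91.

\bibitem{SU} R. Schoen, K. Uhlenbeck, A regularity theory for harmonic maps, J. Differential Geom. 17 (1982), 307--335.

\bibitem{St} M. Struwe, Partial regularity for biharmonic maps, revisited, Calc. Var. Partial Differential Equations 33 (2008), 249--262.

\bibitem{Sz} P. Strzelecki, On biharmonic maps and their generalizations, Calc. Var. Partial Differential Equations 18 (2003), 401--432.

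\bibitem{Wa} C. Wang, Stationary biharmonic maps from $\R^m$ into a Riemannian manifold, Comm. Pure Appl. Math. 57 (2004), 419--444.

\end{thebibliography}

\end{document}
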